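\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\x}{\times}
\newcommand{\bd}{\partial}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title[Measured foliations of dimension two]{Realization of real homology by measured foliations of dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented manifold of dimension at least five, and fix a field of oriented $2$-planes with Euler class $e$. We prove that a class $a\in H_2(M,\RR)$ is the Ruelle-Sullivan class of a smooth foliation with a smooth invariant transversal measure, homotopic to the given field, whenever its Gromov norm satisfies $\|a\|<-2\la e,a\ra$. The inequality $\|a\|\leq -2\la e,a\ra$ is necessary, unless the field allows a sphere leaf, and in that case every class is realized. This is the measure-preserving counterpart of Thurston's theorem that every $2$-plane field is homotopic to a foliation, in a setting where the $h$-principle is false.
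\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $M$ be a closed connected oriented smooth manifold of dimension $n=q+2$, with $q\geq 2$. A closed oriented surface in $M$ carries an integral homology class. A real class needs a weighted family of leaves instead. This idea goes back to S. Schwartzman \cite{Sc} for curves, and to D. Ruelle and D. Sullivan \cite{RS}, who attached a closed current to every oriented lamination with a transversal measure.

\medskip

V. Mu\~noz and R. P\'erez-Marco \cite{MP1,MP2} asked which real classes arise in this way. They showed that every class is carried by an immersed uniquely ergodic solenoid, and that self-intersection is an obstruction to embedding it. Their solenoids have Cantor transversals and occupy a thin subset of $M$. Here we consider the most regular form of the question, for classes of dimension two: the leaves must fill $M$ and the measure must be smooth. Such a \emph{measured foliation} is the same as a closed, nowhere vanishing, decomposable $q$-form $\omega$. Its Ruelle-Sullivan class $a\in H_2(M,\RR)$ is the Poincar\'e dual of $[\omega]$.

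\medskip

Without the measure the problem is flexible. W. Thurston \cite{Th1} proved that every $2$-plane field on $M$ is homotopic to a foliation. His proof, like the later ones in \cite{EM2,Me2}, fills holes with components of Reeb type, which have no smooth invariant measure. With the measure, there are existence theorems on open manifolds \cite{Ha} (see also \cite{LM,FPT}) and for leaves of dimension one \cite{Gr2,Mc2}. For surfaces in a closed manifold there is a true obstruction. If $e$ is the Euler class of the leaves, then $\la e,a\ra$ is their average Euler characteristic. A. Connes \cite{Co} proved that it cannot be positive unless some leaf is a sphere.

\medskip

We show that the sharp form of this inequality is the only obstruction, apart from the case of equality. Let $\|a\|$ be Gromov's $\ell^1$ seminorm \cite{Gr1}. Let $\tau$ be a field of oriented $2$-planes with Euler class $e$. We call $\tau$ \emph{spherical} if there is a class $s$ in the image of $\pi_2(M)\to H_2(M,\ZZ)$ with
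$$
\la e,s\ra=2,\qquad \la w_2(M),s\ra=0\,.
$$
A sphere leaf of a foliation homotopic to $\tau$ would give such a class. We say that $(\tau,a)$ is \emph{realized} if there is a measured foliation with Ruelle-Sullivan class $a$ whose tangent field is homotopic to $\tau$.

\begin{theorem}\textbf{\em (Realization Theorem)}\label{thm:main}
Let $n\geq 5$ and $a\in H_2(M,\RR)$.
\begin{enumerate}
\item If $\tau$ is not spherical, then $(\tau,a)$ is realized if
$$
\|a\|<-2\la e,a\ra\,,
$$
and only if $\|a\|\leq-2\la e,a\ra$.
\item If $\tau$ is spherical, then $(\tau,a)$ is realized for every $a$.
\end{enumerate}
\end{theorem}

The class $a$ need not be rational, and nothing is assumed about the normal bundle of $\tau$. The new part of the theorem is existence. The necessary condition is a foliated version of Gromov's inequality for surfaces, analogous to Thurston's inequality for taut foliations of $3$-manifolds \cite{Th2}. We claim no novelty for it, but we prove it in the appendix. The seminorm vanishes when $\pi_1(M)$ is amenable, and so we get:

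\begin{corollary}\label{cor:amenable}
Let $n\geq5$ and let $\pi_1(M)$ be amenable. Then $(\tau,a)$ is realized whenever $\la e,a\ra<0$. In particular, every oriented $2$-plane field with non-zero real Euler class is homotopic to a measured foliation. Every non-zero class in $H_2(\TT^n,\RR)$ is the Ruelle-Sullivan class of a measured foliation of the torus.
\end{corollary}

The construction also works in dimension four, with embedded surfaces in place of the seminorm.

\begin{theorem}\label{thm:four}
Let $n=4$ and let $\tau$ have trivial normal bundle. Let $N\subset M$ be a closed connected oriented surface with $N\cdot N=0$ and $\la e,[N]\ra\leq\chi(N)-6$. Then the class dual to $[N]$ contains a nowhere vanishing closed $2$-form $\omega$ with $\omega\wedge\omega=0$, whose kernel is homotopic to $\tau$ outside a point.
\end{theorem}

We do not decide the case $\|a\|=-2\la e,a\ra$. Also, our foliations have compact leaves, so they are not minimal.

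\medskip

The proof starts from the wrinkling theorem of Y. Eliashberg and N. Mishachev \cite{EM1}, which gives a measured foliation with finitely many singularities (section \ref{sec:wrinkles}). Connes' theorem shows that these cannot all be removed locally. We cancel them against other singularities, which we place beforehand in a \emph{reservoir}. The reservoir is crossed by a family of closed leaves whose Euler characteristic is larger than $\tau$ prescribes. The strict inequality in theorem \ref{thm:main} is what provides these leaves. Increasing their weight makes the reservoir as large as we wish, and it does not change the wrinkles.

In section \ref{sec:closing} we gather the wrinkles into closed folds and connect them to the reservoir. The cancellation then becomes a problem about functions on a $3$-manifold, which is solved in section \ref{sec:round}. It leaves circles of critical points, and these can be removed because $q\geq2$. The pieces are assembled in sections \ref{sec:reservoir} and \ref{sec:realization}. Trading two critical points for a critical circle is due to D. Asimov \cite{As}, and G. Meigniez \cite{Me1} used it for foliations of codimension one. Folds are moved and eliminated, for another purpose, in \cite{EGM}.

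\section{Measured foliations and wrinkles}\label{sec:wrinkles}

All objects are of class $C^\infty$, and $\eta$ is the standard volume form of $\RR^q$.

\begin{definition}\textbf{\em (Measured foliation)}
A measured foliation is a $q$-form $\omega$ which is locally the pull-back of $\eta$ by a submersion. The leaves are tangent to $\ker\omega$ and are oriented by $\omega$ and the orientation of $M$. A transversal is an embedded $q$-manifold $T$ on which $\omega$ does not vanish. We orient it by $\omega$ and put $\Vol(T)=\int_T\omega$.
\end{definition}

\begin{lemma}\label{lem:helix}
Every flow-box of a measured foliation contains transversal discs of arbitrarily large volume.
\end{lemma}

\begin{proof}
Take coordinates $(x,y)\in\RR^2\x\RR^q$ with $\omega=\eta$, and a small $\epsilon>0$. Put
$$
x=(\epsilon u/L,0),\qquad y_1+iy_2=(2\epsilon+v)\exp(iu),
$$
with $0\leq u\leq L$, $|v|\leq\epsilon$, and $|y_j|\leq\epsilon$ for $j\geq3$. This is an embedded transversal, and its volume is proportional to $L$.
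\end{proof}

Let $\Gamma$ be the groupoid of germs of diffeomorphisms of $\RR^q$ preserving $\eta$. A $\Gamma$-structure $H$ on $M$ is a Haefliger cocycle: local maps $f_i$ to $\RR^q$, not necessarily submersions, with transitions in $\Gamma$ (see \cite{Ha}). It has a normal bundle $\nu H$, a differential $dH:TM\to\nu H$, and a closed form $\omega_H=f_i^*\eta$. We write $a(H)\in H_2(M,\RR)$ for the class dual to $[\omega_H]$. A homotopy is a $\Gamma$-structure on $M\x[0,1]$.

\begin{definition}\textbf{\em (Formal measured foliation)}
A formal measured foliation is a pair $(H,\Phi)$, where $\Phi:TM\to\nu H$ is a surjective bundle map. Its plane field is $\ker\Phi$. It is genuine where $\Phi=dH$.
\end{definition}

The class $a(H)$ and the homotopy class of $\ker\Phi$ do not change under homotopy. The next result is due to A. Haefliger \cite{Ha} and D. McDuff \cite{Mc1}. Its last degree rests on Thurston's theorem that the group of compactly supported volume preserving diffeomorphisms is perfect.

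\begin{theorem}\label{thm:HM}
For $q\geq3$, the map $B\Gamma\to B\mathrm{SL}(q,\RR)\x K(\RR,q)$ given by the normal bundle and the class of the volume form has a $(q+1)$-connected homotopy fibre.
\end{theorem}

Let $Q(x)$ be $x_1^2+x_2^2$ (the \emph{definite} type) or $x_1^2-x_2^2$ (the \emph{indefinite} type). Define $w:\RR^{q-1}\x\RR\x\RR^2\to\RR^{q-1}\x\RR$ by
$$
w(\xi,z,x)=\big(\xi,\ z^3+3(|\xi|^2-1)z+Q(x)\big)\,.
$$
The \emph{membrane} is the disc $\{x=0,\ |\xi|^2+z^2\leq1\}$. Its boundary is the singular set of $w$. Its image is called the \emph{lens}.

\begin{definition}\textbf{\em (Wrinkle)}
A wrinkle of a closed $q$-form $\omega$ is an open set, identified with a neighborhood of the membrane, on which $\omega=w^*\Omega$ for a positive volume form $\Omega$ defined near the lens. The regularized plane field is the kernel of $(d\xi,\alpha)$. Here $\alpha$ is the differential of the last component of $w$, with the coefficient of $dz$ changed near the membrane so as to be positive on $\{x=0\}$.
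\end{definition}

The form $-x_1^2-x_2^2$ gives nothing new, since we can change the signs of $z$ and of the last coordinate of the target. The sign of $\Omega$ is adjusted by changing that of $\xi_1$.

\begin{proposition}\label{prop:wrinkling}
Let $A\subset M$ be a compact domain and let $(H,\Phi)$ be genuine near $\bd A$. After a homotopy which is constant near $A$, the form $\omega_H$ on $M-A$ is a measured foliation except for finitely many disjoint wrinkles, and $\ker\Phi$ is its regularized plane field there.
\end{proposition}

\begin{proof}
The structure $H$ is induced by the zero section of $\nu H$ from a measured foliation of codimension $q$ defined near that section \cite{Ha}. Triangulate $\overline{M-A}$ so finely that each simplex is sent into a flow-box. Transversality to a foliation is an open relation invariant under diffeomorphisms. Such relations satisfy the relative, $C^0$-dense $h$-principle near a polyhedron of positive codimension \cite[section 7.2]{EM3}. So we can make $(H,\Phi)$ genuine near the $(n-1)$-skeleton, with each simplex still sent into a flow-box.

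On each $n$-simplex, $H$ is now given by a map to $\RR^q$ which is a submersion near the boundary, and $\Phi$ extends its differential. The wrinkling theorem (\cite{EM1}, see also \cite[theorem 6.1]{EGM}) says that such a pair is homotopic, relative to a neighborhood of the boundary, to a map whose only singularities are disjoint copies of $w$, together with its regularized differential.
\end{proof}

\section{Round functions}\label{sec:round}

We fix $\Sigma=S^1\x S^{q-2}$ if $q\geq3$, and $\Sigma=S^1$ if $q=2$. The projection of a product onto $\Sigma$ is denoted by $\sigma$. Let $\kappa$ be the pull-back to $\Sigma$ of the volume form of $S^{q-2}$, with $\kappa=1$ if $q=2$. It is closed and nowhere zero.

In this section $h$ is a function on a $3$-manifold $W$. All modifications have compact support in the interior.

\begin{definition}\textbf{\em (Round function)}
A block of $h$ is a submanifold $S^1\x S\subset W$, where $S$ is a compact planar surface, on which $h$ depends only on the second factor. The function is round if its critical set lies in the interior of finitely many disjoint blocks.
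\end{definition}

\begin{lemma}\textbf{\em (Twisting)}\label{lem:twist}
Let $h$ be round and let $\Omega$ be a positive volume form on $\Sigma\x\RR$. The form $(\sigma,h)^*\Omega$ on $\Sigma\x W$ can be modified over the blocks into a measured foliation. Up to a homotopy supported over the blocks, its tangent field does not depend on $\Omega$.
\end{lemma}

\begin{proof}
For each block choose a $2$-form $\beta$, compactly supported in the interior of $S$, which does not vanish on the critical set of $h$. Take
$$
\omega=(\sigma,h)^*\Omega+\kappa\wedge\beta\,.
$$
This form is closed. Its two terms have degrees one and two in the directions of $S$, and the first vanishes only over the critical set. So $\omega$ is nowhere zero. It is pulled back from $\Sigma\x S$, which has dimension $q+1$, so it is decomposable. The last statement holds because the positive volume forms are a convex set.
\end{proof}

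\begin{lemma}\textbf{\em (Pushing down)}\label{lem:push}
Suppose that $h=f(u)+|v|^2$ in coordinates $(u,v)\in\RR\x\RR^2$ near an arc $\gamma=\{v=0\}$. Let $\tilde f\leq f$ agree with $f$ near the ends of $\gamma$. Then $h$ can be modified in an arbitrarily thin neighborhood of $\gamma$ so that its critical points there are those of $\tilde f(u)+|v|^2$.
\end{lemma}

\begin{proof}
Take $h-\varphi(|v|)(f-\tilde f)(u)$, where $\varphi$ is a non-increasing cut-off function equal to $1$ near $0$. Its derivative with respect to $|v|$ is positive for $v\neq0$.
\end{proof}

Such coordinates extend along any arc on which $f'\neq0$, by solving $f(u')=h-|v|^2$ for a new coordinate $u'$. So a critical point $p$ of index one can be \emph{lowered} to a level $c$ along any two disjoint descending arcs which continue its two descending branches and end below $c$. Each level between $c$ and $h(p)$ then acquires a thin tube joining its points on the two arcs. At level $c$ these points are pinched together to form the new critical point. Applying this to $-h$, we can \emph{raise} a critical point of index two.

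The next lemma is a local form of Asimov's lemma on round handles \cite{As}.

\begin{lemma}\textbf{\em (Merging)}\label{lem:merge}
Let two non-degenerate critical points, of indices one and two, lie in a compact connected subset of a level which contains no other critical point. Then $h$ can be modified in an arbitrarily small neighborhood of this subset so that they are replaced by a block.
\end{lemma}

\begin{proof}
Take a compact connected neighborhood of the subset in its level, and saturate it by the gradient lines between two nearby levels. We get a cobordism which is a product along its side. It is obtained from its lower face $L$ by attaching a $1$-handle and a $2$-handle along disjoint sets. The singular level is the quotient of $L$ by the two attaching spheres. Since it is connected, the attaching circle $C$ of the $2$-handle is in the same component of $L$ as one foot of the $1$-handle.

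Let $C_1$ be obtained from $C$ by a finger move which takes it through the center of this foot. Let $C_2$ be a small circle through the center of the other foot. Attach a round handle $S^1\x[-1,1]^2$ along annuli around $C_1$ and $C_2$, in such a way that the part over a short arc of $S^1$ is the given $1$-handle. The rest is a $2$-handle. Its attaching curve follows $C_1$, crosses the $1$-handle, goes around $C_2$ and comes back. As $C_2$ bounds a disc, this curve is isotopic to $C_1$ pushed to one side of the first foot. We can choose that side by choosing the side of the second foot on which $C_2$ lies. For one choice the curve is isotopic to $C$.

So our cobordism is a round handle attached to $L$, by a diffeomorphism which is the identity on $L$ and along the side. It therefore carries a function equal to $h$ near its boundary, whose critical set is the core of the round handle, and which is a constant plus $u_1^2-u_2^2$ near this core.
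\end{proof}

\begin{definition}\textbf{\em (Eye)}
An eye is a neighborhood $E$ of $[-1,1]\x\{0\}$ in $\RR\x\RR^2$, however thin, with the function $g(z,x)=z^3-3z+Q(x)$. Its critical points are $o_-=(1,0)$ at level $-2$ and $o_+=(-1,0)$ at level $2$.
\end{definition}

\begin{proposition}\label{prop:definite}
On a definite eye, $g$ can be modified into a round function.
\end{proposition}

\begin{proof}
Choose $z_0<-1$ and $z_1>1$ with $\gamma=[z_0,z_1]\x\{0\}\subset E$. Near $(z_0,0)$ we use the coordinates $(t,x)$, with $t=g$. Let $t_0=g(z_0,0)$. Let $C$ be a small circle through $0$ in the $x$-plane, and let $\rho$ be the signed distance to $C$. Let $D$ be a small disc centered at $(t_0,0)$ in the $(t,\rho)$-plane.

On $C\x D$ replace $t$ by $t-\Lambda\varphi$, where $\varphi$ is a radial bump function on $D$, non-increasing in the radius and equal to $1$ at the center. On the ray $\{\rho=0,\ t\geq t_0\}$ the derivative in $t$ is still positive. So the new critical points lie in a block which misses $\gamma$.

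The restriction $f$ of the new function to $\gamma$ increases on $[z_0,-1]$, and $f(z_0)<-2$ if $\Lambda$ is large. Hence there is $\tilde f\leq f$ with $\tilde f'>0$ which agrees with $f$ near $z_0$ and $z_1$. Lemma \ref{lem:push} removes $o_-$ and $o_+$.
\end{proof}

To remove an indefinite eye we need a supply of other critical points.

\begin{definition}\textbf{\em (Reservoir)}\label{def:reservoir}
The reservoir is a compact orientable $3$-manifold $P$ with a function $h$. It consists of the column $Z=D^2\x[-4,4]$, where $h$ is the last coordinate $t$, and of thin neighborhoods of the following six critical points and their branches.
\begin{enumerate}
\item Three points $p_1,p_2,p_3$ of index one at level $5$. Their descending branches arrive at the top disc of $Z$, except for one branch of $p_1$. This free branch stops at level $9/2$.
\item Three points $r_1,r_2,r_3$ of index two at level $-5$. Their ascending branches arrive at the bottom disc of $Z$.
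\end{enumerate}
The eleven points of arrival lie over distinct interior points of $D^2$.
\end{definition}

The manifold $P$ is a handlebody, and the indices of the zeros of $dh$ add up to zero. So we can fix a nowhere vanishing $1$-form $\alpha_P$ on $P$ which equals $dh$ near $\bd P$.

\begin{proposition}\label{prop:indefinite}
Let $W$ be the union of $P$, an indefinite eye $E$, and a thin tube around a descending arc which joins the free branch of $p_1$ to the half-axis $\{z>1,\ x=0\}$ of $E$. Then $h$ can be modified into a round function on $W$.
\end{proposition}

\begin{proof}
Prolong the eleven branches across $Z$ as vertical segments, and keep a twelfth vertical segment in reserve. All our modifications are thin, and we make them avoid the segments not yet used.

We can lower $p_2$ or $p_3$, or raise any $r_i$, along its two segments to any level in $(-4,4)$. It then lies in the component of that level which contains the disc of $Z$. By lemma \ref{lem:merge}, it can be merged with any critical point of the other index in that component. We say that it \emph{absorbs} that point.

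(1) Bend the prolonged free branch just before it reaches $o_-$, so that it crosses level $-2$ on the singular cone of $o_-$ and ends slightly lower. Lower $p_1$ along this arc and along its vertical segment to a level slightly below $-2$. Absorb it with $r_1$. Every level from $-2$ up to $4$ now contains a tube joining $Z$ to the arc.

(2) At level $-2$ this tube joins $o_-$ to the disc of $Z$. Fix $c$ slightly greater than $-2$. Absorb $o_-$ with $r_2$, by a modification which stays below level $c$.

(3) Near the former point $o_-$, level $c$ is a hyperboloid of one sheet. Hence a compact connected regular piece of this level contains the disc of $Z$, the tube, and a point of the middle axis $\{|z|<1,\ x=0\}$. Create in $Z$, close to level $c$, a cancelling pair of critical points $o_1$ and $o_2$ of indices one and two. In a thin slab over the connected piece, steer one ascending branch of $o_2$ to the reserve segment and the other to the middle axis. Bend the latter just before it reaches $o_+$, so that it crosses level $2$ on the singular cone of $o_+$ and ends slightly higher. Raise $o_2$ along these two arcs to a level slightly above $2$. Absorb $o_1$ with $r_3$, and $o_2$ with $p_2$.

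(4) At level $2$, the tube created by raising $o_2$ joins $o_+$ to the disc of $Z$. Absorb $o_+$ with $p_3$.

All the critical points now lie in five disjoint blocks.
\end{proof}

\section{Closing up the wrinkles}\label{sec:closing}

We now replace all the wrinkles of one type by a single product $\Sigma\x E$. On such a product the regularized plane field is the kernel of $(d\sigma,\alpha_E)$, where $\alpha_E$ is $dg$ with the coefficient of $dz$ made positive on the axis.

\begin{proposition}\label{prop:closing}
Let $\omega$ be a measured foliation with finitely many wrinkles on a connected open set $O\subset M$. Let $\Sigma\x[0,1]\subset O$ be a positively oriented transversal away from the wrinkles, with a trivialization along it of the tangent bundle of the leaves. Fix a type $Q$ and a number $v>0$. Then $\omega$ can be modified in a compact subset of $O-(\Sigma\x[1/2,1])$, by an exact form, so that:
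\begin{enumerate}
\item The wrinkles of type $Q$ have disappeared and the others are unchanged. The only new singularities lie in a product $\Sigma\x E$, with $E$ an eye of type $Q$, on which $\omega=(\sigma,g)^*\Omega_E$ for a positive volume form $\Omega_E$ on $\Sigma\x\RR$.
\item The set $\Sigma\x\{z>1,\ x=0\}$ is prolonged by a transversal $T^+$, diffeomorphic to $\Sigma\x(0,1]$, which ends with $\Sigma\x[1/2,1]$. The trivialization given by the coordinates $x$ extends along $T^+$ to the given one.
\item $\Vol(T^+)>v+\Omega_E(\Sigma\x[-2,2])$.
\item The regularized plane field changes by a homotopy with compact support in $O$.
\end{enumerate}
This holds also if there are no wrinkles of type $Q$.
\end{proposition}

\begin{proof}
\emph{Step 1. A track through the wrinkles.} In each wrinkle of type $Q$, enlarge the membrane slightly to a disc $\Delta_j\subset\{x=0\}$. This disc is transversal outside the membrane. By lemma \ref{lem:helix}, take also a transversal disc $\Delta_0$ whose volume exceeds $v+1$ plus the total volume of the lenses.

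Join $\Sigma\x\{0\}$ to the boundary of each of these discs by an arc. Since $q\geq2$, generic arcs are nowhere tangent to the leaves. They are also disjoint, and their interiors miss the other membranes and all the pieces above, which have codimension two. Thicken them to thin transversal bands. We obtain an embedded manifold $T$, the boundary connected sum of $\Sigma\x[0,1]$ with discs.

By the disc theorem there is a positively oriented parametrization $(\sigma,z)$ of $T$ by $\Sigma\x[-3,3]$ with two properties. Near each membrane it is given by the wrinkle coordinates $(\xi,z)$, where $\xi$ ranges over a disc $D_j\subset\Sigma$, and these discs are disjoint. Also, $\Delta_0$ and $\Sigma\x[1/2,1]$ lie in $\{z>2\}$, and $\sigma$ is the given projection on the latter.

The coordinates $x$ of the wrinkles, and the given trivialization, extend along the bands to normal coordinates $x$ along all of $T$. For this we may have to change the sign of $x_2$ in some wrinkles, which preserves $w$.

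\emph{Step 2. A normal form.} Let $\mu$ be a function on $\Sigma$ which equals $|\xi|^2-1$ near the closed unit disc of each $D_j$ and is positive elsewhere. Put $\mu_-=\max(-\mu,0)$ and
$$
K=\{(\sigma,z)\in T\,;\ z^2\leq\mu_-(\sigma)\}\,.
$$
This is the union of the membranes and $\Sigma\x\{0\}$. The map $(\sigma,z)\mapsto(\sigma,z^3+3\mu z)$ equals $w$ near the membranes, and is a local diffeomorphism at the other points of $K$. So near $K$ the restriction of $\omega$ to $T$ is the pull-back by this map of a positive volume form $\Omega$, which we extend to $\Sigma\x\RR$.

Near a point of $K$ outside the membranes, project onto $T$ along the leaves and apply this map. Call the result $(\sigma,t)$, and define $z$ off $T$ by $z^3+3\mu z=t-Q(x)$. This agrees with the wrinkle coordinates where both are defined. We get coordinates $(\sigma,z,x)$ on a neighborhood of $K$ in $M$ in which
$$
\omega=(\sigma,F)^*\Omega,\qquad F=z^3+3\mu(\sigma)z+Q(x)\,.
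$$
Fix $\delta>0$ so small that this holds on the closure of
$$
\cV=\{|x|<\delta,\ |z|<\delta+\sqrt{\mu_-}\}\,.
$$

For any $\epsilon>0$ we may assume that $\mu\leq2\epsilon$, without changing $\delta$. Indeed, choose $\mu'$ equal to $\mu$ where $\mu\leq\epsilon$, and with $0<\mu'\leq\min(\mu,2\epsilon)$ elsewhere. Where $\mu>0$, define a new coordinate $z'$ by $z'^3+3\mu'z'=z^3+3\mu z$. It equals $z$ where $\mu\leq\epsilon$, and $|z'|<\delta$ implies $|z|<\delta$.

\emph{Step 3. The perturbation.} Fix, independently of $\epsilon$, a cut-off function $\varphi=\varphi_1(\sigma,z)\varphi_2(x)$ with compact support in $\cV$ and equal to $1$ near $K$. Replace $F$ by $F'=F-9\epsilon\varphi z$. This changes $\omega$ by the differential of a form supported in $\cV$. Where $\varphi=1$ we have
$$
F'=z^3-3\zeta z+Q(x),\qquad \zeta=3\epsilon-\mu\geq\epsilon\,.
$$
As $\epsilon\to0$, the derivative of $F'$ in $(z,x)$ converges uniformly to that of $z^3-3\mu_-z+Q(x)$, which vanishes only on $K$. So for small $\epsilon$ the map $(\sigma,F')$ is a submersion outside $\{x=0,\ z^2=\zeta\}$, and $\varphi=1$ near $\{x=0,\ z^2\leq\zeta\}$. Substituting $(\zeta^{1/2}z,\zeta^{3/4}x,\zeta^{3/2}t)$ for $(z,x,t)$ gives the product $\Sigma\x E$ of (1).

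The part of $T$ above $z=\sqrt\zeta$ is the transversal $T^+$ of (2). It contains $\Delta_0$, and $\Omega_E(\Sigma\x[-2,2])$ tends to the total volume of the lenses as $\epsilon\to0$. This gives (3).

Before and after the perturbation, the regularized field on $\cV$ is the kernel of a pair $(d\sigma,\alpha)$ with two properties. The coefficient of $dz$ in $\alpha$ is positive where $x=0$. The $dx$ part of $\alpha$ has positive scalar product with $dQ$ where $x\neq0$. These conditions are convex, which gives (4).
\end{proof}

\section{Cancellation against a reservoir}\label{sec:reservoir}

Let $(H,\Phi)$ be a formal measured foliation on $M$, with plane field $\tau$ and Euler class $e$.

\begin{definition}\textbf{\em (Adapted surface)}
A closed connected oriented surface $N\subset M$ is adapted, with slack $k\in\{0,1,2,\dots\}$, if its normal bundle is trivial, $H|_N$ is homotopic to a constant $\Gamma$-structure, and
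$$
\la e,[N]\ra=\chi(N)-2k\,.
$$
\end{definition}

If $k>0$, adding a small handle to $N$ gives an adapted surface in the same class with slack $k-1$.

\begin{theorem}\label{thm:core}
Let $n\geq4$. Let $N_1,\dots,N_l$ be disjoint adapted surfaces, where $N_1$ has slack at least $3$. There is $\lambda_0$ such that, for all $\lambda_1\geq\lambda_0$ and $\lambda_2,\dots,\lambda_l\geq0$, the class
$$
a(H)+\sum_i\lambda_i[N_i]
$$
is the Ruelle-Sullivan class of a measured foliation. Its tangent field is homotopic to a field which equals $\tau$ outside a ball.
\end{theorem}

\begin{proof}
By adding handles we may assume that the slack is $3$ for $N_1$ and $0$ for the other surfaces.

\emph{Step 1. Placing the reservoir.} Take disjoint tubular neighborhoods $N_i\x D^q$. Fix a positively oriented embedding $\Sigma\x\RR\subset D^q$, a closed ball $B\subset\Sigma\x(-3,3)$, and a disc $\Delta\subset N_1$. Embed $P$ in $\Delta\x\RR$ so that its column is $D^2\x[-4,4]$ for a smaller disc $D^2\subset\Delta$, and the rest of $P$ lies in $\{|t|>4\}$. Put
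$$
\cR=\Sigma\x P\subset\Delta\x D^q,\qquad A=\cR\cup\bigcup_i(N_i\x B)\,.
$$
The set $A$ is a regular neighborhood of a polyhedron of codimension at least two, so $M-A$ is connected.

We define a model formal measured foliation near $A$. The $\Gamma$-structure is given by the map to $D^q$ which is $(\sigma,h)$ on $\cR$ and the projection on each $N_i\x B$. The bundle map is $(d\sigma,\alpha_P)$ on $\cR$, and the differential of the projection elsewhere. The model is genuine near $\bd A$.

Its Euler number on $N_i$ is $\chi(N_i)$ for $i\geq2$. On $N_1$ it is $\chi(N_1)-6$. To see this, consider the part of $(N_1\x[-4,4])\cup P$ where $h\geq0$. There $dh$ has three zeros of index $-1$, while $\alpha_P$, extended by $dt$, has none. The two forms agree on the boundary except along $N_1\x\{0\}$. By the Poincar\'e-Hopf theorem, the Euler number of $\ker\alpha_P$ on $N_1\x\{0\}$ is that of $\ker dh$ minus $6$.

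We claim that $(H,\Phi)$ is homotopic to a structure which agrees with the model near $A$. On $N_i\x D^q$ we may assume that $H$ is given by a map to $\RR^q$, and this map can be prescribed near $A$. Then $\Phi$ is a section of a bundle with fibre homotopy equivalent to $\mathrm{SO}(n)/\mathrm{SO}(2)$. This fibre is simply connected, and its $\pi_2$ is detected by the Euler number of the kernel. So $\Phi$ and the model are homotopic over each $N_i\x B$. Over $\cR$ both are homotopic to the differential of the projection. For $\Phi$ this holds because $\cR$ lies in a ball. For the model it holds because $P$ has the homotopy type of a graph, so that $\alpha_P$ is homotopic to $dt$. The component of $A$ containing $\cR$ has the homotopy type of $N_1\vee\cR$, and the claim follows.

\emph{Step 2. Wrinkling and closing.} Apply proposition \ref{prop:wrinkling} and write $\omega=\omega_H$. The free branch of $p_1$ continues slightly outside $A$, and its product with $\Sigma$ is a transversal. Apply proposition \ref{prop:closing} to this transversal in $M-A$, with the indefinite type and with $v=\eta(\Sigma\x[3,9/2])$. We get a product $\Sigma\x E$ and a transversal $T^+$, which we continue up to level $9/2$ of the free branch.

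Apply proposition \ref{prop:closing} once more, with the definite type, starting from a short transversal in $\Sigma\x\{z<-1,\ x=0\}\subset\Sigma\x E$. We work in the complement of $A$, $T^+$ and $\Sigma\x[-1,1]\x\{0\}$, which is connected. After shrinking $E$ we get a product $\Sigma\x E'$, with $E'$ definite, joined to $\Sigma\x E$ by a transversal. No wrinkles remain. Nothing so far depends on the $\lambda_i$.

\emph{Step 3. Increasing the weights.} On $N_i\x B$ add to $\omega$ the pull-back of a non-negative $q$-form of integral $\lambda_i$, supported in the interior of $B$. This does not change the leaves, and it adds $\lambda_i[N_i]$ to the class. On $\Sigma\x Z$ the form $\omega$ is still pulled back from a volume form on $\Sigma\x[-4,4]$, whose total volume $v_Z$ now exceeds $\lambda_1$.

If $\lambda_1$ is large, there is a positive volume form $\Omega$ on $\Sigma\x\RR$ which equals $\eta$ for $|t|\geq3$, equals $\Omega_E$ near $\Sigma\x[-2,2]$, and satisfies
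$$
\Omega(\Sigma\x[-2,9/2])=\Vol(T^+),\qquad \Omega(\Sigma\x[-4,4])=v_Z\,.
$$
The first equation is arranged on $2<t<3$, using (3) of proposition \ref{prop:closing}. The second is then arranged on $-3<t<-2$.

By Moser's theorem \cite{Mo}, we can parametrize $T^+$ by $\Sigma\x(-2,9/2]$, keeping the given parametrizations near both ends, so that $\omega$ restricts to $\Omega$. Likewise we reparametrize the factor $\Sigma\x[-4,4]$ of $\Sigma\x Z$, by a diffeomorphism isotopic to the identity relative to the ends, so that $\omega$ becomes the pull-back of $\Omega$. Thicken $T^+$ along the leaves, using the trivialization in (2) of proposition \ref{prop:closing}. We obtain an embedding of $\Sigma\x W$, with $W$ as in proposition \ref{prop:indefinite}, on which
$$
\omega=(\sigma,h)^*\Omega\,.
$$

\emph{Step 4. Removing the singularities.} By propositions \ref{prop:indefinite} and \ref{prop:definite}, we can make the functions on $W$ and $E'$ round. Lemma \ref{lem:twist} then gives a measured foliation on all of $M$.

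Let $W^*$ be the union of $W$, $E'$ and a thin tube joining $E$ to $E'$. The last modification takes place in $\Sigma\x W^*$. This set is obtained from $\cR$ by attaching a collar along the product of $\Sigma$ with a disc. So it is ambient isotopic to $\cR$, and it lies in a ball. Since $q<n$, a closed $q$-form with compact support in an $n$-ball is exact. Hence step 4 does not change the class, and it changes the regularized plane field only inside a ball.
\end{proof}

It remains to control the plane field on the last cell. The Grassmannian $G$ of oriented $2$-planes in $\RR^n$ is simply connected. The group $\pi_n(G)$ acts on homotopy classes of plane fields by modification in a ball, and we write this action as $\tau+c$.

\begin{proposition}\label{prop:lastcell}
Apply the above construction, with the same surfaces, to two formal measured foliations with plane fields $\tau$ and $\tau+c$. The choices can be made so that, if the first gives the tangent field $\tau'$, then the second gives a field homotopic to $\tau'+c$.
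\end{proposition}

\begin{proof}
In step 1 we can make the two structures agree on all of $N_i\x D^q$, since their homotopy class there is determined by the Euler number. Then the plane fields agree on the ball $\Delta\x D^q$. As $G$ is simply connected, they differ by $c$ relative to this ball, and hence relative to $\cR$.

Steps 2 and 3 change the regularized fields by homotopies relative to $\cR$, apart from the Moser isotopy, which preserves the column and its foliation. After shrinking, we can use the same manifold $W^*$ and the same round functions in both cases. The two embeddings of $\Sigma\x W^*$ extend that of $\cR$ by a collar, so after an ambient isotopy relative to $\cR$ they coincide.

The two regularized fields are now equal on $\Sigma\x W^*$, which retracts by deformation onto $\cR$. So they differ by $c$ relative to $\Sigma\x W^*$. By lemma \ref{lem:twist}, step 4 replaces both by the same field on $\Sigma\x W^*$, up to homotopy relative to the boundary.
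\end{proof}

\section{Realization of $H_2(M,\RR)$}\label{sec:realization}

We use the description of the seminorm in degree two by surfaces (see \cite{BG}). If $b\in H_2(M,\RR)$ is rational, then $\|b\|$ is the infimum of $-2\chi(S)/m$, over all maps $S\to M$ of closed oriented surfaces without sphere components which represent $mb$, with $m\geq1$.

\begin{lemma}\label{lem:surfaces}
Let $n\geq5$, and let $b$ be a rational class with $\|b\|<-2\la e,b\ra$. Then a positive multiple of $b$ is represented by a connected embedded surface $N$ with trivial normal bundle and $\la e,[N]\ra=\chi(N)-2k$, for an integer $k\geq3$.
\end{lemma}

\begin{proof}
Choose $S\to M$ as above with $\chi(S)>\la e,[S]\ra$. Let $j$ be the number of its components and let $d$ be even. Replace each component by a connected cover of degree $d$, and join these covers by $j-1$ tubes. The result $N$ has class $d[S]$, and
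$$
\chi(N)-\la e,[N]\ra=d\big(\chi(S)-\la e,[S]\ra\big)-2(j-1)\,.
$$
This is even, and it is at least $6$ for large $d$. By general position $N$ can be embedded. Its normal bundle is oriented of rank $q\geq3$, and $w_2(M)$ vanishes on $[N]$ because $d$ is even. So the normal bundle is trivial.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
A sphere leaf has Euler number $2$, and its normal bundle is flat, hence trivial. So a foliation homotopic to a non-spherical field has no sphere leaves. The necessity in (1) is then theorem \ref{thm:inequality}.

For the existence, note that the classes $b$ with $\|b\|<-2\la e,b\ra$ form an open convex cone. In case (1) the class $a$ lies in it, so $a$ is a positive combination of rational classes in the cone. By lemma \ref{lem:surfaces} and general position,
\begin{equation}\label{eqn:sum}
a=\sum_i\lambda_i[N_i],\qquad\lambda_i>0,
\end{equation}
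where the $N_i$ are disjoint surfaces as in that lemma.

In case (2), represent $s$ by an embedded sphere. Its normal bundle is trivial and $\la e,s\ra=\chi(S^2)$. Since $\|s\|=0$, the class $a-ms$ lies in the cone for large $m$. So we get (\ref{eqn:sum}) again, with this sphere as an additional last term.

Since $\dim M=q+2$, theorem \ref{thm:HM} gives a $\Gamma$-structure $H$ with normal bundle $TM/\tau$ and $a(H)=0$. Let $\Phi$ be the projection $TM\to TM/\tau$. On each $N_i$ the classes $w_2(M)$ and $w_2(\tau)$ vanish, so $TM/\tau$ is trivial there. By theorem \ref{thm:HM} again, $H|_{N_i}$ is homotopic to a constant structure. So the $N_i$ are adapted, and $N_1$ has slack at least $3$.

By theorem \ref{thm:core}, for large $t$ there is a measured foliation $\omega$ with class $ta$. Then $\omega/t$ has class $a$. Its tangent field is homotopic to $\tau+c$ for some $c\in\pi_n(G)$. Now repeat the argument with the same surfaces, starting from $\tau-c$, which has the same Euler class. By proposition \ref{prop:lastcell}, the new tangent field is homotopic to $\tau$.
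\end{proof}

\begin{proof}[Proof of corollary \ref{cor:amenable}]
The seminorm vanishes by \cite{Gr1}, which gives the first two statements. For $a\neq0$ in $H_2(\TT^n,\RR)$, some coordinate projection $\TT^n\to\TT^2$ does not annihilate $a$. Compose it with a map $\TT^2\to S^2$ of degree $\pm1$, and view $S^2$ as the space of oriented planes in $\RR^3\subset\RR^n$. For one of the two signs we get a plane field with $\la e,a\ra<0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:four}]
Let $H$ be the constant $\Gamma$-structure, and let $\Phi$ be given by a trivialization of $TM/\tau$. Modulo $2$ we have $\la e,[N]\ra=\la w_2(M),[N]\ra=N\cdot N=0$. So $N$ is adapted with slack at least $3$. Apply theorem \ref{thm:core} and divide the resulting form by $\lambda_1$.
\end{proof}

\begin{example}
Let $M=S_g\x\TT^q$, where $S_g$ has genus $g\geq2$ and $q\geq3$. Let $a=[S_g]$, so that $\|a\|=4g-4$. The manifold is parallelizable, and a map $S_g\to S^2$ of degree $j$ defines a plane field $\tau_j$ with trivial normal bundle and $\la e,a\ra=2j$. Together with the projection onto $\TT^q$, each $\tau_j$ gives a formal measured foliation of class $a$. By theorem \ref{thm:main}, $(\tau_j,a)$ is realized for $j<1-g$ and is not realized for $j>1-g$. So the $h$-principle fails, and for $1-g<j\leq0$ it fails although Connes' inequality holds.
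\end{example}

\appendix

\section{The norm of a measured foliation}\label{sec:norm}

\begin{theorem}\label{thm:inequality}
If a measured foliation of $M$ has no sphere leaf, then its Ruelle-Sullivan class $a$ and the Euler class $e$ of its leaves satisfy $\|a\|\leq-2\la e,a\ra$.
\end{theorem}

\begin{proof}
Let $\pi=\pi_1(M)$. By Gromov's duality and mapping theorems \cite{Gr1}, it is enough to prove $\la c,a\ra\leq-2\la e,a\ra$ for every alternating invariant $2$-cocycle $c:\pi^3\to[-1,1]$.

By Thurston's jiggling lemma \cite{Th1}, $M$ has a fine triangulation in general position with respect to the foliation. It cuts almost every leaf into polygons. After subdividing them, we have a Borel family of simplicial triangulations of the leaves, of bounded degree. The transversal measure gives finite masses $n_0,n_1,n_2$ to the sets of vertices, edges and triangles. We have $3n_2=2n_1$. The Gauss-Bonnet formula for measured foliations \cite{Co,Be} gives $n_0-n_1+n_2=\la e,a\ra$.

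Lift the triangulations to the universal cover of $M$. For a $\pi$-equivariant Borel map $\ell$ from the lifted vertices to $\pi$, integrate $c(\ell v_0,\ell v_1,\ell v_2)$ over the oriented triangles of the leaves of $M$. Two choices of $\ell$ change the integrand by the coboundary of a bounded function on the edges. Each edge lies in two triangles and the measure is invariant, so the integral does not depend on $\ell$. When $\ell$ comes from a Borel fundamental domain, the integral is $\la c,a\ra$.

The compact leaves form a saturated Borel set. Each of them, say $L$, contributes $\la c,[L]\ra\leq-2\chi(L)$, because it is not a sphere. So we may restrict all the masses to the non-compact leaves, and we must bound the integral by $-2(n_0-n_1+n_2)=n_2-2n_0$.

Fix $m$. Partition the vertices, in a Borel way, into finite connected sets with at least $m$ elements. The Voronoi cells of a maximal $2m$-separated Borel set will do. In each set choose a spanning tree $Y$. As long as some triangle outside $Y$ has two edges in $Y$, add it to $Y$ together with its third edge. The third edge was not already in $Y$, since otherwise we would obtain a non-zero $2$-cycle in a non-compact surface. So $Y$ stays contractible and keeps the same vertices, and the process ends.

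Let $Y$ finally have $y_0$ vertices, $y_1$ edges and $y_2$ triangles. A triangle outside $Y$ has at most one edge in $Y$. Hence the number of triangles with an edge in $Y$ is
$$
y_2+(2y_1-3y_2)=2(y_1-y_2)=2(y_0-1)\,.
$$
No triangle has edges in two different complexes $Y$, because these have disjoint sets of vertices.

Since each $Y$ is contractible, we can choose $\ell$ constant on each of its lifts. As $c$ is alternating, every triangle with an edge in some $Y$ then contributes zero. The remaining triangles have mass at most $n_2-2n_0+2n_0/m$, and each contributes at most $1$. Letting $m\to\infty$ ends the proof.
\end{proof}

\end{document}
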